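# The bicanonical map of every fake projective plane is an embedding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no fake projective plane contains a curve of self-intersection one. It follows that all 100 fake projective planes are embedded in P⁹ by their bicanonical systems. We also prove the two-dimensional case of the conjecture of Galkin, Katzarkov, Mellit and Shinder on exceptional collections. The main tools are vanishing theorems for automorphic forms of weights one and two. The second comes from a minimum principle on a Bruhat–Tits building.

## 1. Introduction

There are 50 complex conjugate pairs of fake projective planes [PY, CS]. Borisov and Keum [BK] found equations for one pair in its bicanonical embedding. They record as an open problem whether the bicanonical map of a fake projective plane is always an embedding.

A related conjecture of Galkin, Katzarkov, Mellit and Shinder [GKMS, Conjecture 3.1] concerns planes whose canonical class K is divisible by 3. It predicts that O, O(−1), O(−2) is an exceptional collection for some cube root O(1) of K.

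**Previous results.** The embedding was proved for ten pairs, all having automorphisms, in [K17, GKMS, DD, CK]. Further pairs have been treated individually by computing equations; see [BF, BJL, BM]. The conjecture is known for planes with at least nine automorphisms [GKMS, K17, GKS], for three planes with a torsion-free 2-adic uniformization [F], and for some further planes with automorphisms [LY2].

We settle both problems for all fake projective planes.

**Theorem 1.** *Let X be any fake projective plane.*

1. *X contains no curve C with C² = 1.*
2. *Every line bundle numerically equivalent to 2K is very ample. In particular, |2K| embeds X in P⁹.*
3. *X has an exceptional collection of three line bundles. If K is divisible by 3, it can be taken to be O, O(−1), O(−2) for a cube root O(1) of K.*

As in [GKMS], the orthogonal complement of this collection is a nonzero admissible subcategory with zero Hochschild homology.

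We use the published classification data recalled in §2, Rogawski's results on U(3), and p-adic uniformization. No new computer calculation is needed. The idea of studying small weights on a 2-adic degeneration is due to Fakhruddin [F]. Multiplying translates of a section is a device of [GKMS, K17, CK].

## 2. Preliminaries

### Line bundles and forms

Write X = Π\B, where B is the complex 2-ball. Then Pic X ≅ Z ⊕ T, where T is dual to the finite group H₁(X,Z). The *degree* is normalized by deg K = 3, so curves of degree one are exactly those with C² = 1. A class of degree w has Euler characteristic (w−1)(w−2)/2.

For a lattice Δ ⊂ PU(2,1), let Δ̃ be its preimage in SU(2,1). Let Pic(Δ) be the group of pairs (w,χ), where χ is a finite-order character of Δ̃ with χ(ζ) = ζ^(−w) on the centre. Sections of (w,χ) are *forms of weight w*: holomorphic functions on the cone over B, homogeneous of degree −w, which transform by χ. Thus K = (3,1).

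We have Pic(Π) = Pic X. Indeed, if M has degree w, then 3M − wK is torsion, and taking a cube root of its factor of automorphy puts M in this form.

**Lemma 2.** *Let X be a fake projective plane.*

1. *h⁰(K) = 0, and h⁰(K+t) = 1 for 0 ≠ t ∈ T. Every class of degree four has h⁰ = 3.*
2. *An automorphism ρ of order three has exactly three fixed points, all of type ⅓(1,2). On a ⟨ρ⟩-linearized bundle of degree four, ρ acts on the three fixed fibres by distinct characters, and its three eigenspaces in H⁰ have dimension one.*

*Proof.* The degree three statement is proved in [GKS, §2], and the degree four statement follows from Kodaira vanishing. The fixed points are described in [K08].

Let c₁, c₂, c₃ be the fibre characters. The holomorphic Lefschetz formula gives trace (c₁+c₂+c₃)/3 on H⁰. This trace is an algebraic integer divisible by 1−ζ₃. So the cᵢ are distinct and the trace is zero, as in [GKS, §4]. ∎

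We shall prove the following for every X.

**(A)** No class of degree one is effective.

**(B)** There are non-effective classes Q₁, Q₂, Q₃ of degree two with sum 2K. If K is divisible by 3, one can take all Qᵢ = 2L, where 3L = K.

These imply Theorem 1. Part 1 is (A). By Reider's theorem [Re], failure of part 2 requires a curve C with C² ≤ 0 or with 3C numerically equivalent to K, and neither exists. For part 3, put M₁ = K−Q₁ and M₂ = K−Q₂. By (A), (B), Serre duality and Riemann–Roch, the classes M₁, M₂ and M₁+M₂ = Q₃ have no cohomology. So O, O(−M₁), O(−M₁−M₂) is exceptional.

Both properties are invariant under complex conjugation, so we treat one plane from each pair.

### The classification

We use the following facts from [PY, CS].

Each plane is attached to a CM extension ℓ/k and a cubic division algebra D over ℓ with an involution of the second kind. Let U and G be the unitary and special unitary groups. The group G is SU(2,1) at one real place and compact at the others.

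The algebra D ramifies above a single place 𝔭 of k, which splits in ℓ. Let q be its residue cardinality. The field pairs are (Q, Q(√−a)) for a = 1, 2, 7, 15, 23, and four pairs called C2, C10, C18, C20. We have q = 4 for C2, and q ∈ {2,3,5} otherwise. The field ℓ contains ζ₃ only for C2 and C18.

There is a principal arithmetic group Λ = G(k) ∩ ∏P_v, with each P_v parahoric, whose normalizer Γ̄ in PU(2,1) contains Π. If Λ̄ is the image of Λ, then Γ̄/Λ̄ is C₃² when ζ₃ ∈ ℓ and C₃ otherwise.

We abbreviate the Cartwright–Steger names to (field; 𝒯; suffix). The set 𝒯 specifies the parahorics, with 2I meaning an Iwahori subgroup at 2. The suffix specifies Π inside Γ̄.

- The letters d and D denote determinant conditions. In particular, D₃ requires the reduced norm to have valuation divisible by 3 above 𝔭.
- A symbol vₙ denotes a congruence condition of index n at v.
- Six planes have a suffix containing X. We assume no congruence property for these.

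Apart from these six and the three planes with 21 automorphisms, Π̃ contains a congruence subgroup of G(k) of level prime to 𝔭. The groups H₁(X,Z) are computed in [CS]; most are also tabulated in [LY1, S, CK].

Property (B) is known for the six planes with at least nine automorphisms [K17, GKS]. Property (A) is known for five of them [K17, CK], the exception being (C2; ∅; d₃D₃).

Call a class (w,χ) *congruence* if χ is trivial on a congruence subgroup of G(k) contained in Π̃. Call it *good* if that subgroup can be chosen of level prime to 𝔭.

## 3. Weight one

**Theorem 3.** *There is no nonzero form of weight one for a congruence subgroup of G(k). Hence no congruence class of degree one is effective.*

*Proof.* We use Rogawski's classification [Ro, §§13.3, 14.6]. Since D is a division algebra, every infinite-dimensional automorphic representation of U has a cuspidal base change to GL₃ over ℓ. This is compatible with local base change at the places where U is quasi-split.

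A nonzero form of weight one generates a unitary lowest weight representation of SU(2,1). Extending from G to U, we obtain a unitary automorphic representation π whose component π₀ on U(2,1) restricts to this representation.

The matrix coefficient of the lowest weight vector along the split torus is (cosh t)⁻¹. The Harish-Chandra function is O((1+t)e^(−2t)). So π₀ is not tempered. Its infinitesimal character is integral, being an integral weight shifted by the half-sum of positive roots.

The base change of π₀ therefore has parameter ⊕ z^(aᵢ) z̄^(bᵢ) with aᵢ, bᵢ ∈ Z, and some aᵢ+bᵢ is nonzero. But a local component of a unitary cuspidal representation of GL₃ is generic and unitary. Such a representation of GL₃(C) satisfies |aᵢ+bᵢ| < 1 [Vo]. This is a contradiction. ∎

## 4. Weight two

Let F = k_𝔭. Let Ω be Drinfeld's space, the complement in P² of all F-rational lines, and let 𝔅 be the building of PGL₃(F). Write A′ for the finite adeles of k away from 𝔭. For a compact open subgroup J ⊂ G(A′), put X(J) = (G(k)∩J)\B.

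We use the uniformization theorem of Varshavsky [Va, Theorem 2.13] and Rapoport–Zink [RZ, Chapter 6]. It applies because D has invariant 1/3 at one of the two places above 𝔭.

> For a suitable identification of C with F̄, there is an inner form I of G, compact at infinity, with I(F) = SL₃(F) and I(A′) = G(A′). There are isomorphisms
>
> X(J)^an ≅ I(k)\(Ω × G(A′)/J) = Γ_J\Ω, where Γ_J = I(k)∩J,
>
> compatible with change of J and with the Hecke action of G(A′).

This is the restriction of the cited theorem to one connected component of the tower. One passes from similitude groups to derived groups by strong approximation and Chevalley's congruence theorem for units.

### A function on the building

Take J small. Let M be a line bundle on X(J) with nM ≅ (nw/3)K, where 3 divides n. Let s be a nonzero rational section of M. Since K_Ω = O(−3), the power f = sⁿ is a Γ_J-invariant meromorphic function on the cone over Ω, homogeneous of degree −nw.

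Normalize val so that val(F^×) = Z. A point x ∈ 𝔅 is represented by a basis x₀, x₁, x₂ of F-linear forms and real numbers r₀, r₁, r₂. Let val_x be the monomial valuation with val_x(xᵢ) = rᵢ. Then

φ(x) = val_x(f)/n + (w/3)(r₀ + r₁ + r₂ − val det(x₀,x₁,x₂))

is a well-defined Γ_J-invariant function on 𝔅.

At a vertex v, rescaling and reducing f gives a nonzero homogeneous rational function f̄_v of degree −nw over F̄_q. The neighbours of v correspond to the rational lines H and the rational points p of P²(F_q). Define the *exponents*

a(v,H) = ord_H(f̄_v)/n.

Modulo Z they depend only on M, additively, and they do not change when J is shrunk.

**Lemma 4.**

1. *The initial slope of φ from v towards the neighbour H is a(v,H) + w/3. Towards the neighbour p it is mult_p(f̄_v)/n + 2w/3.*
2. *Away from the rational lines, the divisor of f̄_v is divisible by n. All slopes of φ along an oriented edge are congruent modulo Z.*
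3. *If s is regular, then f̄_v has poles only along rational lines, φ is concave on each simplex, and φ attains its minimum at a vertex.*
4. *If M comes from a G(A′)-equivariant bundle on the tower, then a(v,H) mod Z is independent of H.*

*Proof.* The space Ω is exhausted by affinoids on which quotients of polynomials by products of F-linear forms are dense. So on any finite subcomplex of 𝔅, an analytic f can be replaced by such a quotient without changing valuations or reductions. A meromorphic f is locally a ratio of analytic functions.

The two kinds of edge have directions (1,0,0) and (1,1,0), and evaluating monomials gives (1). For a polynomial P, the function val_x(P) is a minimum of affine functions. For an F-linear form it is affine on each simplex. Since Γ_J is cocompact, (3) follows.

For (2), consider the fibre of Ω → 𝔅 over a vertex, or over a rational interior point of an edge. After a finite field extension it has smooth reduction. This is P² minus the rational lines in the first case, and G_m × (P¹ ∖ P¹(F_q)) in the second.

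The formal model is therefore locally factorial. Since div f is divisible by n, locally f is a constant times a unit times an n-th power. So the reduction of f has divisor divisible by n. On an edge, the jump in the slope of val_x(f) is, up to sign, the degree of this divisor on a general copy of G_m. This proves (2).

For (4), each γ ∈ I(k) acts on Ω compatibly with a Hecke operator. Hence a(γv,γH) ≡ a(v,H) mod Z. By weak approximation I(k) is dense in SL₃(F), so the stabilizer of v in I(k) is transitive on rational lines. ∎

**Theorem 5.** *Suppose q ≢ 1 mod 3. There is no nonzero form of weight two for a congruence subgroup of level prime to 𝔭. Hence no good class of degree two is effective.*

*Proof.* Let L be the tautological weight one bundle on the tower. It is equivariant, and 3L = K. By Lemma 4(4), its exponents at a vertex are all congruent to a single a ∈ ⅓Z.

Taking degrees in Lemma 4(2) gives (q²+q+1)a ∈ Z. Since 3 does not divide q²+q+1, the exponents of L are integers.

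Now let s be a nonzero regular section of 2L, and let v be a vertex minimizing φ. Lemma 4(1) gives a(v,H) ≥ −2/3 for every H. By integrality, a(v,H) ≥ 0. Thus f̄_v is a nonzero polynomial of negative degree, which is absurd. ∎

## 5. The congruence planes

This section treats (C2; ∅; d₃D₃) and the 38 planes that have at most three automorphisms and no X in their suffix.

### 5.1. A class of degree one

Each of the 38 planes has a good class of degree one. To see this, let Π^U be the preimage of Π in U(k). Its centre is the group ℓ¹ of elements of norm one.

If ζ₃ ∉ ℓ, put κ = 1. Otherwise the field is C18, and Π^U fixes a non-hyperspecial vertex at 2, whose stabilizer has reductive quotient U₂(F₂) × U₁(F₂). In that case let κ be the projection to U₁(F₂) = μ₃.

In both cases z ↦ z/κ(z) is trivial on μ₃(ℓ). So there is a character η of ℓ¹ with η(z³) = z/κ(z). For g ∈ Π^U and u³ = det g, set

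χ(g/u) = u·κ(g)⁻¹·η(det g)⁻¹.

Then (1,χ) is a good class.

For (C2; ∅; d₃D₃) we have Π̃ = Λ. Reduction at 𝔭 gives a character Λ → C₂₁ which is injective on the centre μ₃. A suitable power of it defines a congruence class of degree one.

Let T₀ ⊂ T_c ⊂ T be the groups of good and of congruence characters. Theorems 3 and 5 give two criteria for (A).

**(I)** If T = T_c, then every class of degree one is congruence, so (A) holds.

**(II)** For the 38 planes, if 2T ⊂ T₀, then twice any class of degree one is good, so (A) holds.

### 5.2. Constructing characters

We use the following characters. Those at different places are independent by strong approximation. All are good except (e).

**(a)** The characters of Π/(Π∩Λ̄).

**(b)** At an inert place v ∈ 𝒯, the reductive quotient is S(U₂×U₁)(F_v). The second factor gives a character of order |F_v|+1. If F_v = F₂, there is also the sign character of PU₂(F₂) = S₃.

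**(c)** At an odd ramified place, the reductive quotient is SO₃(F_v) = PGL₂(F_v) if v ∉ 𝒯, and SL₂(F_v) if v ∈ 𝒯. We use the quadratic character of PGL₂ and the cubic character of SL₂(F₃). For the suffixes 7₇ and 7′₇, we use the quadratic character of the binary octahedral subgroup, of index seven in SL₂(F₇).

**(d)** Suppose the condition at v = 3 or 7 is that the reduction lies in a Sylow 2-subgroup of SO₃(F_v). This subgroup fixes a nonisotropic line. In an adapted orthogonal basis, the other entries of the third row and column are divisible by a uniformizer ϖ of ℓ_v. So g ↦ g₃₃ mod ϖ² is a character. Its order is divisible by v, as the elements diag(u,u,u⁻²) show.

**(e)** Reduction at 𝔭 maps G(k_𝔭) onto the norm one subgroup of F_(q³), which is cyclic of order q²+q+1. An element of Γ̄ whose reduced norm has valuation ν acts on this group by the exponent q^(±ν).

We have 3 | ν on the D₃ subgroups. For a = 23 the same holds on all of Γ̄. Indeed, the reduced norm generates an ideal (𝔴/𝔴̄)^ν 𝔞³, where 𝔴 lies above 2 and generates the class group C₃.

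**(f)** The Iwahori subgroup of SU₃(Q₂(i)) surjects onto C₂³.

To prove this, use the antidiagonal Hermitian form, and put O = Z₂[i] and ϖ = 1+i. The Iwahori subgroup consists of the integral g with g₃₁ ∈ ϖO. Traces from O are even, so isotropy of the outer rows and columns gives g₁₂, g₂₁, g₂₃, g₃₂ ∈ ϖO. Hence the four corner entries define a homomorphism to SL₂(O/2).

Its image contains the scalar i, the upper unipotent matrices with entries 1 and i, and the lower unipotent matrix with entry ϖ. So the image is the whole group of order 16 that is upper triangular modulo ϖ. This group has abelianization C₂³.

The characters (b)–(d) and (f), and the character (e) when 3 | ν on Π, are Π-invariant. Wherever they are used below, they descend to Π∩Λ̄ and the quotient Π/(Π∩Λ̄) is cyclic. So they extend to Π.

### 5.3. Thirty-four planes

In the tables, [m,n,…] denotes C_m × C_n × ⋯. Counting the listed characters verifies the stated criterion. For example, a cubic character of Π∩Λ̄ together with (a) accounts for a factor of order 9.

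**Criterion (I): 15 planes.**

| Plane | H₁ | Characters |
|---|---|---|
| (7; {7}; D₃7₇) | [2,7] | c, e |
| (7; {3}; D₃) | [2,4,7] | b, c, e |
| (7; {3,7}; D₃), (C20; {3±}; D₃) | [4,7] | b, e |
| (15; 𝒯; D₃) for 𝒯 = ∅, {5}, {3}, {3,5} | [2,2,7], [2,7], [2,3,7], [3,7] | c, e |
| (23; ∅), (23; {23}) | [2,3,7], [3,7] | a, c, e |
| (C2; ∅; d₃D₃), (C10; ∅; D₃) | [2,7] | c, e |
| (C10; {17−}; D₃) | [7] | e |
| (C18; {2}; D₃) | [2,3,13] | a, b, e |

**Criterion (II): 19 planes.**

| Plane | H₁ | Characters |
|---|---|---|
| (1; {2I}) | [2,4,4,3] | a, f |
| (2; {2I}) | [2,2,2,2,3] | a |
| (7; {7}; 7₂₁), (15; {3}; 3₃) | [2,2,2,3] | a |
| (15; {3,5}; 3₃), (15; {3,5}; (D3)₃) | [2,2,3], [3] | a |
| (15; {3}; (D3)₃), (C18; {2}; (dD)₃), (C18; {2}; (d²D)₃) | [2,3] | a |
| (C18; {2I}) | [2,3,3] | a |
| (7; ∅; 7₂₁) | [2,2,3,7] | a, d |
| (15; ∅; 3₃), (15; {5}; 3₃) | [2,2,2,9], [2,2,9] | a, d |
| (7; {3}; 3₃) | [2,2,4,3] | a, b |
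| (7; {3,7}; 3₃), (C20; {3±}; {3±}₃) | [2,4,3] | a, b |
| (7; {5}), (7; {5,7}) | [2,2,9], [2,9] | a, b |

Five of the 38 planes remain.

### 5.4. The four D₃ planes with a = 1, 2

Here T = T₂ × C_N. For a = 1, we have N = 31 and T₂ is C₄ or C₂×C₄. For a = 2, we have N = 13 and T₂ = C₂². Since T has no 3-torsion, K has a unique cube root L. It is good, because 3(L−M) ∈ T₀ for any good class M of degree one.

For a = 1, every quadratic character of Π is good. Indeed, Aut(T₂) is a 2-group, so such a character extends to a quadratic character of Γ̄. Its restriction to the subgroup (1; {2I}) of Γ̄ is good by (f).

The factor C_N is given by (e). Consider canonical models of the Shimura varieties of the adjoint group, over the reflex field ℓ. Their component groups have exponent dividing 3. So X, its C_N-cover and the deck transformations, which are Hecke operators, are defined over an extension of ℓ of 3-power degree.

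The Galois group of this field fixes L and preserves effectivity. It acts on C_N ⊂ T by the cyclotomic character. Since ℓ ∩ Q(ζ_N) = Q, its image contains the Sylow 2-subgroup of (Z/N)^×.

Choose σ acting by −1 on C_N. If a = 2, take σ to be the square of an element acting on T with 2-power order, so that σ is trivial on T₂. In both cases τ+στ is good for every τ ∈ T₂: it has order at most two if a = 1, and it is zero if a = 2.

So for every class M of degree one, M+σM is good. Theorem 5 gives (A).

### 5.5. The plane (7; {7}; D₃7′₇)

Here T = C₂² × C₇, q = 2 and X = X(J). The unique cube root L of K is the tautological bundle.

The group Γ_J is transitive on the vertices of each type. Indeed, I is the definite group for Q(√−7), and J is defined by a binary octahedral subgroup of SL₂(F₇). Replacing that subgroup by a Sylow 2-subgroup gives the type-preserving part of Mumford's lattice, which is unique up to conjugacy because ℓ has class number one. Mumford's lattice is transitive on vertices [M].

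The plane has an automorphism ρ of order three, which we choose to act by 2 on C₇. It fixes the character (c), so it acts trivially on C₂².

Suppose M = L+τ+δ is effective, with τ ∈ C₂² and δ ∈ C₇. By Theorem 5, δ ≠ 0. The ρ-translates of 2M and M+ρM are the six classes 2L+iδ with i ≠ 0. All are effective. Each has h⁰ = 1, by multiplying with the section of M and applying Lemma 2(1).

The bundle δ is Hecke-equivariant, since it comes from a character of G(k_𝔭). So the exponents of Q = 2L+iδ at v are all congruent to −m(v)/7, where 0 ≤ m(v) ≤ 6. For the section of Q, take n = 21 and write m = m(v). By Lemma 4,

f̄_v = P_v²¹ · ∏_H l_H^(−3m).

Here l_H is an equation of H, and P_v is homogeneous of degree m−2 with poles only on rational lines. The initial slopes of φ are

- 2/3 − m/7 + ord_H P_v towards a line H;
- 4/3 − 3m/7 + mult_p P_v towards a point p.

If v′ is a line-neighbour of v, then v is a point-neighbour of v′. Lemma 4(2) then gives m(v′) ≡ 2m(v) mod 7. Replacing i by −i if necessary, we may assume that m takes values in {0,1,2,4}.

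Normalize min φ = 0. At a minimizing vertex v all slopes are nonnegative, so P_v is a polynomial and m ≥ 2. If m = 4, then P_v is a conic through all seven rational points. That is impossible, since it would contain all seven rational lines.

So m = 2, P_v is constant, and the slope towards every line is 8/21. By transitivity, all this holds at every vertex of the same type as v.

Let v′ be a line-neighbour of v. Then m(v′) = 4, and φ(v′) ≤ 8/21 by concavity. A pole of P_(v′) would give a slope at most −19/21, and hence a negative value of φ. So P_(v′) is a conic.

The seven point-neighbours of v′ have the type of v, so φ vanishes at them. The slope from v′ towards the point p is −8/21 + mult_p P_(v′). If φ(v′) < 8/21, concavity makes all seven slopes greater than −8/21, so the conic would contain all seven points. Therefore φ(v′) = 8/21. Now φ is affine on these seven edges, and the conic contains no rational point.

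Finally, use the Q₂-structure on Γ_J\Ω. Its Galois group fixes L, permutes the classes 2L+iδ, and preserves exponents. Since m ≠ 0, the exponents distinguish these classes. So it fixes Q and the unique divisor in |Q|.

The conic is therefore defined over F₂. By Chevalley–Warning it has a rational point. This contradiction proves (A).

### 5.6. Property (B)

Let X be one of the 38 planes, and let M be a good class of degree one. By Theorem 5, the classes K−M, K−M and 2M are non-effective. Their sum is 2K.

In every case above, the 3-primary part of T lies in T₀. If 3L = K, then 3(L−M) ∈ T₀, and hence L−M ∈ T₀. So L is good and 2L is non-effective. This proves (B).

## 6. The plane (7; ∅; D₃X₇)

Let Y be the Borisov–Keum plane (7; ∅; D₃2₇), whose torsion group is C₂⁴. Its cube root L of K extends to Γ̄. We have H⁰(Y,2L) = 0, and H⁰(Y,4L) is an irreducible three-dimensional representation of Aut Y = C₇⋊C₃ [GKMS, GKS]. In particular, H⁰(Y,4L) has no C₇-invariants.

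By [BJL, §2], there is a subgroup Δ ⊂ Γ̄ with a quotient D₁₄ × C₇, where D₁₄ is dihedral of order 14. The groups of X and Y are the preimages of C₂×C₇ and D₁₄ respectively. Since H₁(X,Z) = C₁₄, every class Q on X extends to Δ.

If Q is effective on X, the Δ-translates of a section span a sum of trivial and two-dimensional representations of D₁₄. Square an invariant vector, or multiply the two rotation eigenvectors in a two-dimensional summand. Either way we obtain a nonzero element of H⁰(Δ,2Q).

If deg Q = 1, this is a section of 2L on Y. If Q = 2L, it is a C₇-invariant section of 4L on Y. Both are impossible, so (A) and (B) hold.

## 7. The five remaining planes

These lie in the class (C2; ∅). Let X₀ = Π₀\B be the plane d₃D₃, and put E = Γ̄/Π₀ = C₃². We use the following data of [CS]; see also [BF, §6], [CK, §4] and [S, §4].

- T(X₀) = C₁₄, and E acts nontrivially on its 7-part.
- The planes D₃X₃, (dD)₃X₃, (d²D)₃X₃ and d₃X′₃ have H₁ equal to [2,7,9], [2,9], [2,9] and [2,3,3] respectively. Each of their groups has image of order three in E.
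- The first three groups are normal, of index three, in a subgroup Δ ⊂ Γ̄ of index three which surjects onto E. Each has exactly one normal subgroup with quotient S₃.
- The group of X₉ is a non-normal subgroup of index three in Δ, and has H₁ = [2,3,3].

Let ε be the unique quadratic character of Γ̄, and let W → X₀ be the corresponding double cover, with involution ι. Let L be the unique cube root of K on X₀. We already know (A) for X₀.

**Lemma 6.** *Every class in Pic(Γ̄) has degree divisible by 3. On X₀, every class of degree two has h⁰ ≤ 1, and h⁰(2L) = 0.*

*Proof.* If the first claim failed, X₀ would have an E-linearized bundle of degree four. The group E fixes no point, since a faithful two-dimensional representation of C₃² contains a reflection. So E permutes transitively the three fixed points of any nontrivial element. The three fibre characters would then agree, contrary to Lemma 2. In particular, X₀ has no E-invariant curve of degree two.

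Since h⁰ = 3 in degree four, classes of degree two have h⁰ ≤ 2. For two pencils of degree two, the multiplication map C²⊗C² → C³ has a kernel, so they define the same rational map. Neither pencil has a fixed part, so they coincide.

A pencil of degree two would therefore be E-invariant. It would then have an invariant member, which is impossible. Likewise, a unique divisor in |2L| would be invariant. ∎

### 7.1. The first four planes

Let X = Π\B be one of them. Put Π₁ = Π∩Π₀ and X₁ = Π₁\B. Then X₁ → X is a cyclic triple cover. The triple cover X₁ → X₀ is not Galois, since T(X₀) has no 3-torsion. Its Galois closure is defined by a class ψ of order three on W, with ιψ = −ψ.

**Proof of (B).** We have

H⁰(X₁,2L) = H⁰(X₀,2L) ⊕ H⁰(W,2L+ψ) = H⁰(W,2L+ψ).

Suppose this space has dimension at least three. The norm t ↦ t·ιt then defines a morphism P² → |4L| = P² given by quadrics. It has degree four.

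By (A) for X₀ and Lemma 6, a general member of |4L| is reduced and irreducible. If it is the norm of C, its preimage is C+ιC with C irreducible. Only one of these two components has class 2L+ψ. So the morphism has degree one, a contradiction. Hence h⁰(X₁,2L) ≤ 2.

The class L has three extensions L₀, L₁, L₂ to ΠΠ₀. Each satisfies 3Lᵢ = K, as one checks at a fixed point of type ⅓(1,2). Since H⁰(X₁,2L) = ⊕ H⁰(X,2Lᵢ), some 2Lᵢ is non-effective on X. This proves (B).

**Proof of (A).** Suppose s is a nonzero section of a class M of degree one on X. Then 3M−K ∈ 3T(X).

The 3-part of 3T(X) consists of characters of Π/Π₁. Its 2-part comes from ε. Its 7-part occurs only for D₃X₃, where it comes from (e). So on X₁, the class 3M is the pullback of a class P on X₀. Write P = K+3η or P = K+3η+ε, where 7η = 0. We have η = 0 unless X is D₃X₃.

Let t₀, t₁, t₂ be the conjugates of s over X₀. After rescaling them, the trace of s³ is t₀³+t₁³+t₂³ ∈ H⁰(X₀,P). The norm t₀t₁t₂ has a class P′ with 3P′ = 3P, so P′ = P. Lemma 2 gives

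t₀³ + t₁³ + t₂³ = λt₀t₁t₂ for some λ ∈ C.

The tᵢ have no common divisor, since it would descend to a curve of degree one on X₀. They do have a common zero. Indeed, the ample divisors of t₀ and t₁ meet on the Galois closure, and the equation forces t₂ to vanish there.

Thus [t₀:t₁:t₂] has a point of indeterminacy. A meromorphic map from a smooth surface to an elliptic curve has none. So the cubic above is singular, hence a union of three lines. The tᵢ therefore span a two-dimensional space V.

The group Π₀ acts on P(V) through S₃. Let u₊ and u₋ be the eigenvectors of C₃ ⊂ S₃. They are forms of weight one on W, interchanged by ι, and their classes differ by ±ψ. The product t₀t₁t₂ is a combination of u₊³ and u₋³, so these cubes have class P on W.

Every 3-torsion class on W is ι-anti-invariant, since its norm to X₀ is zero. Hence, after relabelling, u± has class L+η±ψ. The divisors of u± are irreducible, because their norms have degree two on X₀.

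If η = 0, put g = 1. Otherwise choose g ∈ Δ∩ker ε with gη = 2η. This g fixes ψ, since the S₃-quotient of Π₀ extends to the action of Γ̄ on Γ̄/Δ. The two products

u₊·gu₊·g²u₊ and u₋·gu₋·g²u₋

are then sections of K_W. Their divisors differ, since their components have different classes. But h⁰(K_W) = h⁰(K)+h⁰(K+ε) = 1. This contradiction proves (A).

### 7.2. The plane X₉

Let X be this plane and let Y be (dD)₃X₃.

*Step 1: Pic(Δ) = Pic X.* Restriction of characters from Δ to the group of X is injective, because that subgroup is non-normal of prime index. The characters of E together with ε already give 18 = |T(X)| characters. So the character group of Δ is E^∨ × ⟨ε⟩ = T(X), and all these characters extend to Γ̄.

It remains to find a class of degree one on Δ. Let ρ generate Δ/π₁(Y). Exactly 18/3 = 6 elements of T(Y) = C₁₈ are ρ-invariant. Hence (ρ−1)T(Y) = T(Y)[3].

For the cube root L₀ of §7.1, the difference ρL₀−L₀ is trivial on Π₁, so it lies in T(Y)[3]. Some class of degree one on Y is therefore ρ-invariant. It extends to a class M ∈ Pic(Δ).

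*Step 2: a formula for h⁰.* Put Δ′ = Δ∩ker ε. This is the kernel of the action of Γ̄ on Γ̄/Δ, so Γ̄/Δ′ = S₃. Let c have order three in this quotient, and let j generate Δ/Δ′.

The triple cover X → Δ\B is defined by a cubic character θ of Δ′ with jθ = −θ. The only such characters are ±θ. Indeed, they restrict injectively to Δ′∩π₁(Y), and π₁(Y) has only one S₃-quotient.

Since 3M−K extends to Γ̄, the character cM−M of Δ′ is 3-torsion. Splitting it into j-invariant and anti-invariant parts gives

cM = M + e + bθ, with e ∈ E^∨ and b ∈ Z/3.

Suppose b = 0. Then c⁻¹M = M−e, whereas conjugating by j gives c⁻¹M = M+e. So e = 0, and M is S₃-invariant on Δ′. The Schur multiplier of S₃ is trivial, so this class extends to Γ̄. That contradicts Lemma 6. Hence b ≠ 0.

Write h(Q) = h⁰(Δ,Q). If Q has degree w ∈ {1,2}, then c(Q−we) = Q±θ on Δ′. Also h⁰(X,Q) = h(Q) + h⁰(Δ′,Q±θ). Therefore

**h⁰(X,Q) = h(Q) + h(Q−we) + h(Q−we+ε).**  (∗)

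For w = 1 every term on the right vanishes, by (A) for Y. This proves (A) for X.

*Step 3: proof of (B).* Let S be the set of classes Q ∈ Pic(Δ) of degree two with h(Q) ≠ 0. Curves of degree two on Y are reduced and irreducible. By Lemma 2(2), h = 1 in degree four.

Multiplying sections, we see that an equality Q₁+Q₂ = Q₃+Q₄ with all Qᵢ ∈ S forces {Q₁,Q₂} = {Q₃,Q₄}. So the nonzero differences of elements of S are distinct. This gives |S|(|S|−1) ≤ 17, and hence |S| ≤ 4. It also shows that S never contains both Q and Q+ε.

Now work in the nine-element set of degree two classes modulo ε. Let S̄ be the image of S, and let A be the complement of S̄+2e. Then |A| ≥ 5. By (∗), every element of A has a lift which is non-effective on X. There is some a ∈ A∖S̄, and both lifts of a are non-effective.

Since 2|A| > 9, there are a′, a″ ∈ A with a+a′+a″ = 2K modulo ε. Choose non-effective lifts of a′ and a″, and then the lift of a that makes the sum exactly 2K.

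Finally, if K is divisible by 3, the doubles of its nine cube roots represent all nine classes modulo ε. One of them lifts a and is non-effective. This proves (B).

## 8. Conclusion

Property (A) was known for the five pairs recalled in §2. We proved it for 34 pairs in §5.3, four in §5.4, one in §5.5, one in §6 and five in §7.

Property (B) was known for the six pairs recalled in §2. We proved it for 38 pairs in §5.6 and six in §§6–7.

Both properties hold for all 50 pairs, and Theorem 1 follows. ∎

We do not claim that every class of degree two is non-effective, and we do not address the conjecture of [GKMS] in higher dimension.
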